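\documentclass[11pt,a4paper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\m{\mathbb}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Prime factors of torsion orders\\ of Fano complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the torsion order of a very general hypersurface of degree $d\geq 4$ in $\m P^d$ is divisible by every integer up to $d$. So its prime factors are exactly those of Roitman's upper bound $d!$. The analogous statement holds for complete intersections of index one and dimension at least three. We also prove that, for $4\leq m\leq d$, divisibility by $m$ persists up to index $\sum_{j\leq d-m}\binom{d-3}{j}$. There are examples over $\m Q$ in all cases.
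\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$. Its {\it torsion order} $\Tor(X)$ is the least positive integer which kills the degree zero part of $\CH_0(X_K)$ for every field $K\supset k$. Equivalently, it is the least multiple of the diagonal that has a decomposition. It equals $1$ if $X$ is stably rational, and it divides the degree of every dominant rational map $\m P^{\dim X}\dashrightarrow X$. For complete intersections there is a classical upper bound, due to Roitman.

\begin{theorem}[\cite{Ro}, {\cite[Proposition 4.1]{CL}}]\label{roitman}
If $X$ is a smooth Fano complete intersection of multidegree $(d_1,\ldots,d_c)$, then $\Tor(X)$ divides $d_1!\cdots d_c!$.
\end{theorem}

The problem is to decide how much of this bound is attained when $X$ is very general. Consider a Fano hypersurface of degree $d$ and dimension $N\geq 3$. Chatzistamatiou and Levine \cite{CL} showed that $\lcm(1,\ldots,d)$ divides the torsion order of the generic hypersurface, taken over the function field of the parameter space. This gives no information over an algebraically closed field. There, building on Koll\'ar \cite{Ko} and Totaro \cite{To}, they obtained the prime powers $q$ with $d\geq q\lceil (N+2)/(q+1)\rceil$, provided that $q$ is odd or $N$ is even.

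Schreieder \cite{Sc} then obtained, for $d\geq 4$, all integers $m\leq d-\log_2N$. His bound was refined by Lange and Schreieder \cite{LS} and extended to complete intersections by Lange and Zhang \cite{LZ}. For $m>d/2$, these results require the index $r$ of $X$ to satisfy
\begin{equation}\label{old}
r\leq 2^{d-m}-m.
\end{equation}
Recently Hotchkiss \cite{Ho} for $d\geq 5$, and B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4$, used quadratic forms to show that $\Tor(X)\neq 1$ in all dimensions.

Even for index one, these results leave undecided the primes $p$ with $d-\log_2 d<p<d$. For instance, they never say whether an odd prime $p$ divides the torsion order in degree $p+1$. Here we determine the prime factors in index one.

\begin{theorem}\label{main}
Let $X$ be a very general Fano complete intersection of index $1$, dimension at least $3$ and multidegree $(d_1,\ldots,d_c)$, and let $d:=\max d_i$. Then $\Tor(X)$ is divisible by $\lcm(1,\ldots,d)$. In particular, a prime divides $\Tor(X)$ if and only if it divides $d_1!\cdots d_c!$.
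\end{theorem}

The hypothesis on the dimension is needed, because del Pezzo surfaces are rational. For hypersurfaces we get the exact exponent of every prime $p>d/2$. We do not determine the exponents of the smaller primes. For example, the very general quintic fourfold has torsion order $60$ or $120$.

The same construction works far beyond index one.

\begin{theorem}\label{range}
Let $X$ be a very general Fano complete intersection of index $r$ and largest degree $d$, and let $4\leq m\leq d$. Then $m$ divides $\Tor(X)$ in each of the following cases:
\begin{description}
\item{{\rm (i)}} $r\leq\sum_{j=0}^{d-m}\binom{d-3}{j}$;
\item{{\rm (ii)}} $m$ is a prime, $m>d/2$ and $r\leq\binom{2d-m-3}{d-m}$.
\end{description}
\end{theorem}

For fixed $d-m$ these bounds grow like $d^{\,d-m}$, whereas the range (\ref{old}) is empty for large $d$. In degree $100$, the prime $97$ was not known to occur for any index; it occurs for all $r\leq 161700$. In both theorems, the stated divisibility also holds for a Zariski dense set of complete intersections defined over $\m Q$.

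We detect zero-cycles by a determinant of valuations, which we show to be invariant under rational equivalence modulo a prime power. No resolution of singularities is needed. This invariant is a tropical counterpart of Koll\'ar's differential forms on inseparable covers \cite{Ko}. Tropical forms have been paired with tropical zero-cycles before, see \cite{Mu}. Equations involving $m$-th powers with monomial coefficients are used in \cite{Sc}, and the idea of reducing complete intersections to affine hypersurfaces is in \cite{LZ}.

\bigskip
\noindent{\bf Notation}

All fields have characteristic zero, apart from residue fields, and very general varieties are complex. A complete intersection of multidegree $(d_1,\ldots,d_c)$ in $\m P^M$ has all $d_i\geq 2$, and its index is $M+1-\sum d_i$. The torsion order of a variety over $\m Q$ is computed over $\overline{\m Q}$. Valuations are additive and real valued, with $v(0)=+\infty$. For an integer vector $a$ we write $x^a:=\prod x_i^{a_i}$ and $|a|:=\sum a_i$, and we put $\mathbf 1:=(1,\ldots,1)$.

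\section{Basics on valuations and skeleta}\label{basics}

We refer to \cite{EP} for valued fields and to \cite{BPR} for non-archimedean curves.

Fix a prime $\ell$ and an integer $n\geq 3$. Let $k:=\overline{\m Q}$, with a valuation $v$ such that $v(\ell)=1$. Choose real numbers $\rho_2,\ldots,\rho_n\in(0,1/n)$ such that $1,\rho_2,\ldots,\rho_n$ are linearly independent over $\m Q$. Extend $v$ to $k(t_2,\ldots,t_n)$ by $v(t_i)=\rho_i$, and let $K$ be the completion. Let $\m K$ be the completion of an algebraic closure $\overline K$, and let $G:={\rm Gal}(\overline K/K)$. Then
$$v(K^*)=\m Q\oplus\bigoplus\m Z\rho_i,\qquad v(\m K^*)=\m Q\oplus\bigoplus\m Q\rho_i.$$
Let $\pi:v(\m K^*)\to\m Q^{n-1}$ be the projection to the coefficients of the $\rho_i$, and put $\bar v:=\pi\circ v$. Notice that $\bar v$ vanishes on $k^*$.

If $P$ is a closed point of a $K$-variety and $f_2,\ldots,f_n$ are units at $P$, we define
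$$[f_2,\ldots,f_n]_P:=[K(P):K]\,\det\big(\bar v(f_2(P)),\ldots,\bar v(f_n(P))\big).$$

\begin{lemma}\label{point}
The number $[f_2,\ldots,f_n]_P$ is an integer.
\end{lemma}

\begin{proof}
The lattice $\bar v(K(P)^*)$ contains $\m Z^{n-1}$ with index equal to the ramification index of $K(P)/K$. Since $K$ is complete, this index divides $[K(P):K]$, by Ostrowski's lemma (see \cite[\S 3.3]{EP}).
\end{proof}

Now let $C$ be a smooth projective irreducible curve over $K$, and let $\Phi\subset K(C)^*$ be a finitely generated subgroup. Choose a finite $G$-invariant set $D\subset C(\overline K)$ which contains the zeros and poles of the elements of $\Phi$ and at least three points of each geometric component. The analytification of $C_{\m K}\setminus D$ has a unique minimal {\it skeleton} $\Sigma$, which is therefore $G$-invariant. It is a finite metric graph whose vertices are points of type $2$. Its edges are segments, with length in $v(\m K^*)$, and rays, one going to each point of $D$. For $f\in\Phi$ the following holds \cite[\S\S 2--4 and Theorem 5.15]{BPR}.
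\begin{description}
\item{{\rm (S1)}} The function $v(f)$ is continuous on $\Sigma$ and affine with integer slope on each edge. Its values at the vertices lie in $v(\m K^*)$.
\item{{\rm (S2)}} The outgoing slopes of $v(f)$ at a vertex have sum zero. The slope along the ray going to $P\in D$ is $\ord_P(f)$; if it is zero, then $v(f)=v(f(P))$ on the ray.
\item{{\rm (S3)}} Each open edge $\varepsilon$ is the skeleton of an open annulus or punctured disc $A_\varepsilon$. These are pairwise disjoint, and $v(f)$ factors through the retraction $A_\varepsilon\to\varepsilon$. If $v(f)$ has slope $\mu\neq 0$ on $\varepsilon$ and takes there the value $v(\tau)$, with $\tau\in\m K^*$, then $f-\tau$ has $|\mu|$ zeros in $A_\varepsilon$, counted with multiplicity.
\end{description}
These properties are preserved when we subdivide $\Sigma$ at a finite $G$-invariant set of points of type $2$. We subdivide at the midpoints of the segments, so that no element of $G$ reverses an edge.

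Let $\varepsilon$ be an oriented edge starting at a vertex $\xi$. Rays are always oriented away from their vertex. For $f\in\Phi$, consider the column vector
$$\nu_\varepsilon(f):=\big(\text{slope of $v(f)$ on $\varepsilon$},\ \pi(v(f)(\xi))\big)\in\m Z\times\m Q^{n-1}.$$
Fix $g\in\Phi$ and define
$$[f_2,\ldots,f_n]_\varepsilon:=\#(G\varepsilon)\,\det\big(\nu_\varepsilon(g),\nu_\varepsilon(f_2),\ldots,\nu_\varepsilon(f_n)\big).$$
This depends only on the orbit $G\varepsilon$, because the functions are defined over $K$.

\begin{lemma}\label{edge}
Let $f_2,\ldots,f_n\in\Phi$. Then:
\begin{description}
\item{{\rm (a)}} $[f_2,\ldots,f_n]_\varepsilon$ changes sign when a segment $\varepsilon$ is reversed;
\item{{\rm (b)}} for every vertex $\xi$, the sum of $[f_2,\ldots,f_n]_\varepsilon$ over the orbits of oriented edges starting in $G\xi$ is zero;
\item{{\rm (c)}} if $\varepsilon$ is a ray going to a point over the closed point $P\in C$, and the $f_i$ are units at $P$, then $[f_2,\ldots,f_n]_\varepsilon=\ord_P(g)\,[f_2,\ldots,f_n]_P$;
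\item{{\rm (d)}} $[f_2,\ldots,f_n]_\varepsilon$ is an integer.
\end{description}
\end{lemma}

\begin{proof}
Reversing $\varepsilon$ changes the sign of the first row of the matrix and adds multiples of this row to the others. This gives (a).

The sum in (b) is the sum of the determinants over all oriented edges starting in $G\xi$. Expand each determinant along the first row. The cofactors depend only on the starting vertex, so the sum vanishes by (S2). In (c), the first row is $(\ord_P(g),0,\ldots,0)$ and $\#(G\varepsilon)=[K(P):K]$.

For (d), put $f_1:=g$. Replacing $f_1,\ldots,f_n$ by monomials in them according to a matrix of ${\rm GL}_n(\m Z)$ changes at most the sign of the determinant. So we may assume that $v(f_2),\ldots,v(f_n)$ are constant on $\varepsilon$ and that $v(f_1)$ has slope $\mu\geq 0$. If $\mu=0$ the determinant vanishes. Otherwise, since $v(K^*)$ is dense in $\m R$, we can choose $\tau\in K^*$ such that $v(f_1)$ takes the value $v(\tau)$ on the open edge $\varepsilon$. By (S3), the zeros of $f_1-\tau$ in the annuli or discs of the edges in $G\varepsilon$ form a $G$-invariant divisor of degree $\mu\,\#(G\varepsilon)$. Write it as $\sum n_PP$, with $P$ closed points of $C$. For $i\geq 2$, the number $v(f_i(P))$ is the constant value of $v(f_i)$ on $\varepsilon$. Hence
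$$\#(G\varepsilon)\det\big(\nu_\varepsilon(f_1),\ldots,\nu_\varepsilon(f_n)\big)=\sum n_P\,[f_2,\ldots,f_n]_P,$$
which is an integer by Lemma \ref{point}.
\end{proof}

\section{An invariant of zero-cycles modulo $q$}\label{invariant}

Let $q$ be a power of a prime $p$. Let $U$ be an affine variety over $k$, equipped with:
\begin{itemize}
\item units $x_1,\ldots,x_n\in k[U]^*$;
\item finitely many functions $z_j=x^{a_j}h_j^q$, with $a_j\in\m Z^n\setminus p\m Z^n$ and $h_j\in k[U]$;
\item a finite set $\mathcal F$ of generators of the $k$-algebra $k[U]$ which contains the function $1+\sum z_j$.
\end{itemize}
Consider the points $P$ of $U$ with coordinates in valued extensions of $k$. We write $P\in R$ if
$$v(z_j(P))\geq 0\ \text{ for all } j\qquad\text{and}\qquad v(f(P))\geq 0\ \text{ for all } f\in\mathcal F,$$
and in this case we put $S(P):=\{j:v(z_j(P))=0\}$. We assume that every $P\in R$ satisfies the following conditions.
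\begin{description}
\item{{\rm (H1)}} $v(f(P))>0$ for all $f\in\mathcal F$.
\item{{\rm (H2)}} The vectors $a_j$, $j\in S(P)$, are pairwise linearly independent modulo $p$.
\item{{\rm (H3)}} Either three of these vectors are linearly independent modulo $p$, or there is a linear form $u:\m Z^n\to\m Z/q$ such that $u(a_j)=1$ for all $j\in S(P)$.
\end{description}
Condition (H1), applied to $1+\sum z_j$, shows that $S(P)$ is not empty.

The brackets of Section \ref{basics} are alternating, multilinear and integer valued. So each of them, when defined on $x_1,\ldots,x_n$, determines a vector $W\in\m Z^n$ by
$$[x^{\beta_2},\ldots,x^{\beta_n}]=\det(W,\beta_2,\ldots,\beta_n)\qquad\text{for all }\beta_2,\ldots,\beta_n\in\m Z^n.$$
We denote it by $W(P)$ or $W(\varepsilon)$.

\begin{lemma}\label{linear}
Let $a\in\m Z^n\setminus p\m Z^n$ and let $h$ be a function on which the bracket is defined. Suppose that the bracket vanishes whenever one entry is $x^ah^q$. Then $W\equiv\lambda a \pmod q$ for a unique $\lambda\in\m Z/q$.
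\end{lemma}

\begin{proof}
We have $\det(W,a,\beta_3,\ldots,\beta_n)=-q\,[h,x^{\beta_3},\ldots,x^{\beta_n}]\equiv 0\pmod q$ for all $\beta_i$. Thus $W\wedge a\equiv 0$, and $a$ is part of a basis of $(\m Z/q)^n$.
\end{proof}

Let $P$ be a closed point of $U_K$. If $P\notin R$, we put $\lambda(P):=0$. If $P\in R$ and $j\in S(P)$, then $\bar v(z_j(P))=0$, and Lemma \ref{linear} defines $\lambda(P)\in\m Z/q$ by
\begin{equation}\label{deflambda}
W(P)\equiv\lambda(P)\,a_j\pmod q.
\end{equation}
This does not depend on $j$: if $S(P)$ has more than one element, then (H2) forces $W(P)\equiv 0$.

\begin{proposition}\label{hom}
The map $P\mapsto\lambda(P)$ induces a homomorphism
$$\lambda:\CH_0(U_K)\longrightarrow\m Z/q$$
which vanishes on the points of $U(k)$.
\end{proposition}

\begin{proof}
The last assertion holds because $\bar v$ vanishes on $k^*$.

Let $C$ be the smooth projective model of an integral curve in $U_K$, and let $g\in K(C)^*$. We must show that $\lambda$ vanishes on the cycle that the divisor of $g$ defines on $U_K$. Let $\Phi$ be generated by $g$ and by those of the functions $x_i$, $h_j$ and $f\in\mathcal F$ which are not identically zero on $C$. Every point of the skeleton $\Sigma$ gives a point of $U$ over a valued field. We subdivide $\Sigma$ at the isolated zeros of the functions $v(z_j)$ and $v(f)$, $f\in\mathcal F$. Then, on each open edge, each of these functions is everywhere positive, everywhere zero or everywhere negative. In particular, an open edge is either contained in $R$ or disjoint from it.

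We attach an element $\lambda(\varepsilon)\in\m Z/q$ to every oriented edge. If the open edge is not in $R$, put $\lambda(\varepsilon):=0$. Otherwise some $v(z_j)$ vanishes identically on $\varepsilon$. Then $\nu_\varepsilon(z_j)=0$, and as in (\ref{deflambda}) we define
$$W(\varepsilon)\equiv\lambda(\varepsilon)\,a_j\pmod q.$$
Again this does not depend on $j$. It depends only on $G\varepsilon$, and it changes sign when a segment is reversed.

We {\bf claim} that for each vertex $\xi$ there is a linear form $u:\m Z^n\to\m Z/q$ such that
\begin{equation}\label{claim}
\lambda(\varepsilon)=u(W(\varepsilon))\quad\text{for all edges $\varepsilon$ starting at }\xi.
\end{equation}
Assume this. By Lemma \ref{edge}(b), the sum of $\lambda(\varepsilon)$ over the orbits of edges starting in $G\xi$ is zero. Add these equalities over all orbits of vertices. The two orientations of each segment cancel, so
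\begin{equation}\label{rays}
\sum_{\text{orbits of rays}}\lambda(\varepsilon)=0.
\end{equation}

Let $\varepsilon$ be a ray, with corresponding closed point $P\in C$. Suppose that $\varepsilon$ is in $R$. Then all $v(f)$, $f\in\mathcal F$, are bounded below on $\varepsilon$, so by (S2) these $f$ are regular at $P$. Since they generate $k[U]$, the point $P$ maps to a point $P'$ of $U_K$. We have $P'\in R$, and if $v(z_j)$ vanishes on $\varepsilon$ then $j\in S(P')$. Lemma \ref{edge}(c) gives
\begin{equation}\label{ray}
\lambda(\varepsilon)=\ord_P(g)\,[K(P):K(P')]\,\lambda(P').
\end{equation}
Suppose now that the open ray is not in $R$, and that $P$ maps to a point $P'$ of $U_K$. One of the functions defining $R$ has negative valuation on the whole open ray. As it is regular at $P$, this valuation is constant. Hence $P'\notin R$, and both sides of (\ref{ray}) are zero. So (\ref{rays}) is the required equality.

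We now prove the claim. If $\xi\notin R$, no open edge starting at $\xi$ is in $R$, and we take $u=0$. Let $\xi\in R$. By (H3) there are two cases.

Suppose first that $S(\xi)$ contains three indices, say $1,2,3$, such that $a_1,a_2,a_3$ are independent modulo $p$. Let $\varepsilon$ start at $\xi$. The vectors $\nu_\varepsilon(z_1)$, $\nu_\varepsilon(z_2)$, $\nu_\varepsilon(z_3)$ lie on the line $\m Z\times 0$, so a bracket having two of $z_1,z_2,z_3$ among its entries is zero. By Lemma \ref{edge}(d), for $1\leq i<j\leq 3$,
$$\det(W(\varepsilon),a_i,a_j,\beta_4,\ldots,\beta_n)\equiv[z_i,z_j,x^{\beta_4},\ldots,x^{\beta_n}]_\varepsilon=0\pmod q.$$
Thus $W(\varepsilon)$ lies, modulo $q$, in the span of each pair $a_i,a_j$. Since $a_1,a_2,a_3$ are part of a basis of $(\m Z/q)^n$, we get $W(\varepsilon)\equiv 0$ and $\lambda(\varepsilon)=0$. We take $u=0$ again.

Suppose finally that $u(a_j)=1$ for all $j\in S(\xi)$. If $\varepsilon$ is in $R$, the index $j$ used to define $\lambda(\varepsilon)$ belongs to $S(\xi)$, and (\ref{claim}) is clear. Let $\varepsilon$ be an edge starting at $\xi$ which is not in $R$. By (H1) at $\xi$, all $v(f)$ with $f\in\mathcal F$ are positive on $\varepsilon$. So on the open edge
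$$\min_j v(z_j)<0\qquad\text{and}\qquad v\Big(1+\sum z_j\Big)>0,$$
and the minimum is attained at least twice at every point. As the functions are affine, there are $i\neq j$ with $v(z_i)=v(z_j)<0$ on the whole open edge. By continuity $i,j\in S(\xi)$. Now $\nu_\varepsilon(z_i/z_j)=0$, and $a_i-a_j\notin p\m Z^n$ by (H2). By Lemma \ref{linear}, $W(\varepsilon)$ is a multiple of $a_i-a_j$ modulo $q$. Therefore $u(W(\varepsilon))=0=\lambda(\varepsilon)$.
\end{proof}

\section{Complete intersections with torsion order divisible by $m$}

Fix degrees $d=d_1\geq\cdots\geq d_c\geq 2$ and an integer $m$ with $2\leq m\leq d$. Let $q>1$ be a power of a prime $p$ such that $q$ divides $m$. Put
$$n:=\sum_{i=1}^c(d_i-1),\qquad b:=\max(3,d-1),$$
and assume that $n\geq 3$. We say that a set $\mathcal A\subset\m Z_{\geq 0}^b$ is {\it admissible} if:
\begin{description}
\item{{\rm (A1)}} every $\alpha\in\mathcal A$ has $|\alpha|\leq d-m$, $\alpha_1=0$ and at least three zero entries;
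\item{{\rm (A2)}} for distinct $\alpha,\alpha'\in\mathcal A$, every non-trivial linear combination of $\alpha-\mathbf 1$ and $\alpha'-\mathbf 1$ in $\m F_p^b$ has at least two non-zero entries.
\end{description}
A subset of an admissible set is admissible.

\begin{lemma}\label{sets}
The following sets are admissible:
\begin{description}
\item{{\rm (a)}} the set $\{0\}$;
\item{{\rm (b)}} for $m\geq 4$, the set of $\alpha\in\{0,1\}^b$ with $\alpha_1=0$, $|\alpha|\leq d-m$ and $|\alpha|\equiv d-m\pmod 2$, which has $\sum_{j=0}^{d-m}\binom{d-3}{j}$ elements;
\item{{\rm (c)}} for $m=p\geq 5$ and $p>d/2$, the set of all $\alpha$ with $\alpha_1=0$ and $|\alpha|=d-m$, which has $\binom{2d-m-3}{d-m}$ elements.
\end{description}
\end{lemma}

\begin{proof}
Case (a) is clear. In the other cases $b=d-1$, and $\alpha$ has at least $b-(d-m)=m-1\geq 3$ zero entries. This gives (A1). The count in (b) follows from $\binom{d-2}{j}=\binom{d-3}{j}+\binom{d-3}{j-1}$, and the one in (c) is the number of monomials of degree $d-m$ in $d-2$ variables.

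Let $\gamma:=e(\alpha-\mathbf 1)+e'(\alpha'-\mathbf 1)$ be a non-trivial combination. If $e$ or $e'$ is zero, then $\gamma$ has three non-zero entries by (A1). Assume that $ee'\neq 0$. Then $\gamma_j\neq 0$ whenever $\{\alpha_j,\alpha_j'\}=\{0,1\}$. In case (b) this happens for at least two $j$, by parity.

In case (c), if $e+e'=0$ then $\gamma=e(\alpha-\alpha')$. The vectors $\alpha$ and $\alpha'$ differ in at least two places and their entries are smaller than $p$, so we are done. If $e+e'\neq 0$, then $\gamma_j\neq 0$ whenever $\alpha_j+\alpha_j'\leq 1$. This holds for $j=1$, and also for some $j\geq 2$ because $|\alpha|+|\alpha'|<2(d-2)$.
\end{proof}

Let $\mathcal A$ be an admissible set with $r\geq 1$ elements. Consider the affine space of dimension $n+r+c-1$ with coordinates
$$x_1,\ldots,x_n,\qquad y_\alpha\ \ (\alpha\in\mathcal A),\qquad w_2,\ldots,w_c.$$
A complete intersection of multidegree $(d_1,\ldots,d_c)$ in its projective closure has index $r$ and dimension $n+r-1$.

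Put $n_1:=n$ and $n_i:=n_{i-1}-(d_i-1)$, so that $n_c=d-1$. Put also $w_1:=x_n$ and
$$f_i:=w_i-x_{n_i}x_{n_i+1}\cdots x_{n_{i-1}-1}\,w_{i-1},\qquad i=2,\ldots,c.$$
The polynomial $f_i$ has degree $d_i$. Modulo $f_2,\ldots,f_c$, the coordinate $w_i$ equals the monomial $M_i:=x_{n_i}\cdots x_n$.

We split $x_1,\ldots,x_n$ into $b$ non-empty blocks, with products $s_1,\ldots,s_b$, as follows:
$$
(s_1,\ldots,s_b):=
\begin{cases}
(x_1,\ldots,x_{d-2},M_c) & \text{if } d\geq 4,\\
(x_1,\ M_c/M_{c-1},\ M_{c-1}) & \text{if } d=3,\\
(x_1,\ x_2,\ M_{c-2}) & \text{if } d=2.
\end{cases}
$$
This makes sense because $n\geq 3$. Define
\begin{equation}\label{equation}
F:=x_1\cdots x_n\left(1+\ell\sum_{i=1}^n x_i+\ell\sum_{j=1}^b\frac{1}{s_j}\right)+\sum_{\alpha\in\mathcal A}s^\alpha y_\alpha^m.
\end{equation}
Modulo $f_2,\ldots,f_c$, the product $x_1\cdots x_n$ equals $x_1\cdots x_{d-2}w_c$, which has degree $d-1$. Each $s_j$ equals a coordinate, except that $s_2$ may have degree $2$ when $d=3$. So each $x_1\cdots x_n/s_j$ equals a monomial of degree at most $d$. The same holds for $s^\alpha y_\alpha^m$, since (A1) forces $\alpha=0$ when $b=3$. Hence there is a polynomial $f_1$ of degree at most $d$, with integer coefficients, such that $F-f_1\in(f_2,\ldots,f_c)$.

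For hypersurfaces all this reduces to $n=b=d-1$, $s_j=x_j$ and $f_1=F$.

\begin{proposition}\label{examples}
There is an integer $E$ with the following property. Let $X$ be a smooth complete intersection of multidegree $(d_1,\ldots,d_c)$ whose affine equations have integer coefficients and are congruent to $f_1,\ldots,f_c$ modulo $\ell^E$. Then $q$ divides $\Tor(X)$.
\end{proposition}

\begin{proof}
We regard $X$ as a variety over $k$. Let $U$ be the open subset of its affine part where $x_1\cdots x_n\neq 0$. As the functions $z_j$ of Section \ref{invariant} we take
$$\ell x_i,\qquad \ell/s_j,\qquad s^{\alpha-\mathbf 1}y_\alpha^m.$$
They have the required form, since $\ell$ is a $q$-th power in $k$ and $q$ divides $m$. We call the first two kinds {\it $x$-terms} and the third kind {\it $y$-terms}. We have $F=x_1\cdots x_n(1+\sum z_j)$. Let $B:=n+d+1$, and let $\mathcal F$ consist of
$$\ell^Bx_i^{\pm1},\qquad \ell^By_\alpha,\qquad \ell^Bw_i,\qquad 1+\sum z_j.$$

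Let $P\in R$. We first check (H1), evaluating all functions at $P$. From $v(x_i)\geq-1$ and $v(s_j)\leq 1$ we get
$$|v(x_i)|\leq n,\qquad v(M_i)\geq -n,\qquad |v(x_1\cdots x_n)|\leq n.$$
The $y$-terms give
$$m\,v(y_\alpha)\geq v(x_1\cdots x_n)-v(s^\alpha)\geq-n-d.$$
So (H1) holds for $\ell^Bx_i^{\pm1}$ and $\ell^By_\alpha$. All coordinates of $P$ have valuation at least $-B$, so the equations of $X$ give $v(f_i)\geq E-dB$. The polynomials $w_i-M_i$ and $F$ belong to the ideal $(f_1,\ldots,f_c)$. Their valuations are therefore at least $E-E_0$, for a constant $E_0$ independent of $E$, $X$ and $P$. For large $E$ this gives $v(w_i)\geq -n>-B$ and $v(1+\sum z_j)>0$.

Next we check (H2) and (H3). The product of all the $x$-terms of one block is a positive power of $\ell$, so they cannot all have valuation zero. The exponents of any proper subset of them are independent modulo $p$. Hence the exponents of the $x$-terms in $S(P)$ are independent modulo $p$, and each of them is supported on a single block. By (A1), the exponent of a $y$-term is non-zero modulo $p$ on at least three blocks. By (A2), a non-trivial combination of the exponents of two $y$-terms is non-zero on at least two blocks. It follows that any two exponents from $S(P)$ are independent modulo $p$, which is (H2), and that so are any three which include an $x$-term. The latter gives (H3), unless $S(P)$ has at most two elements or consists of $y$-terms only. In the first case $u$ exists because the exponents are part of a basis of $(\m Z/q)^n$. In the second case we take for $u$ minus the first coordinate, as $s_1=x_1$ and $\alpha_1=0$.

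From Proposition \ref{hom} we get a homomorphism
$$\CH_0(X_K)\longrightarrow\CH_0(U_K)\stackrel{\lambda}{\longrightarrow}\m Z/q.$$
We now find a $K$-point on which it takes the value $1$. Set $y_\alpha=0$ for all $\alpha$, $x_i=t_i$ for $i\geq 2$, and $x_1=\zeta/\ell$. Since $0<\rho_i<1/n$, the equation $F=0$ becomes
$$\zeta^2+(1+\eta)\zeta+\ell^2=0,\qquad\text{with }\eta\in K,\ v(\eta)>0.$$
By Hensel's lemma it has a simple root $\zeta\in K$ with $v(\zeta)=0$. Putting $w_i=M_i$, we obtain a solution of $f_1=\cdots=f_c=0$ at which the Jacobian with respect to $x_1,w_2,\ldots,w_c$ is invertible. The field $K$ is complete. So, for $E$ large and independent of $X$, the implicit function theorem gives a point $P\in U(K)$ with the same coordinates $x_2,\ldots,x_n,y_\alpha$, and with $x_1,w_2,\ldots,w_c$ of the same valuations as before. Then $P\in R$ and $v(\ell x_1(P))=0$. Moreover $\bar v(x_1(P))=0$, and $\bar v(x_2(P)),\ldots,\bar v(x_n(P))$ is the standard basis of $\m Z^{n-1}$. Thus $W(P)=(1,0,\ldots,0)$, which is the exponent of $\ell x_1$, and $\lambda(P)=1$.

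For $P_0\in U(k)$, the cycle $P-P_0$ has degree zero and $\lambda(P-P_0)=1$. Since it is killed by $\Tor(X)$, the integer $q$ divides $\Tor(X)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{range}]
In Theorem \ref{main} the integer $n$ is the dimension, so $n\geq 3$. For each prime power $q\leq d$ we take $m=q$ and $\mathcal A=\{0\}$. In Theorem \ref{range} we have $n\geq d-1\geq 3$. For each prime power $q$ dividing $m$ we take as $\mathcal A$ a subset with $r$ elements of the set in Lemma \ref{sets}(b) or (c).

Choose a different prime $\ell$ for each $q$. By the Chinese remainder theorem, there are integral equations satisfying all the congruences of Proposition \ref{examples} at once. They form a coset of a subgroup of finite index in the lattice of coefficients, hence a Zariski dense set. So there is a Zariski dense set of smooth complete intersections over $\m Q$ whose torsion order is divisible by all these $q$.

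The torsion order does not change under extensions of algebraically closed fields, and in a smooth projective family the torsion order of any geometric fibre divides that of the very general one \cite[\S 1]{CL}. This proves the divisibility in both theorems. The last assertion of Theorem \ref{main} now follows from Theorem \ref{roitman}.
\end{proof}

\begin{remark}
Theorem \ref{main} does not extend to all indices. In fact, if a smooth Fano hypersurface $X$ of degree $d$ contains a linear space $\Lambda$ of dimension $d-2$, then a variant of Roitman's argument shows that $\Tor(X)$ divides $(d-1)!$.

To see this, let $x$ be the generic point of $X$, seen as a point over $L:=\m C(X)$, and fix $y_0\in\Lambda(\m C)$. The line joining $x$ to a point $y\in\Lambda_L$ has contact of order at least $d-1$ with $X$ at $x$ when $y$ satisfies equations of degrees $1,\ldots,d-2$. Their zero locus supports a zero-cycle of degree $(d-2)!$. Each such line either meets $X$ in $(d-1)x+y$ or lies in $X$. Since $y$ is equivalent to $y_0$ and the class of a line section is $dy_0$, in both cases $(d-1)(x-y_0)=0$ over $L(y)$. Pushing forward to $X_L$ gives $(d-1)!\,(x-y_0)=0$.

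Every hypersurface of degree $d$ and large enough dimension contains such a $\Lambda$. So, for $d$ prime, the factor $d$ disappears in large index.
\end{remark}

\end{document}
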